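\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\def\bE{{\mathbb E}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\fg{{\mathfrak g}}
\def\ff{{\mathfrak f}}
\def\eps{{\varepsilon}}
\newcommand{\dist}{\operatorname{dis}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\qed}{\quad\hbox{\vrule width 4pt height 6pt depth 1.5pt}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Brownian Motion and Metrics of Negative Type\\ on Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric space carries a Brownian motion in the sense of L\'evy exactly when its metric is of negative type.
Lee and Naor proved that the Heisenberg group acquires this property after a bi-Lipschitz change of metric.
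We prove the same for
(i) every simply connected nilpotent Lie group, in particular every Carnot group, with a distortion depending only on the dimension,
(ii) every doubling vertex-transitive graph, with a distortion depending only on the doubling constant, and
(iii) every homogeneous Riemannian or sub-Riemannian manifold.
It follows that the word metrics of polycyclic groups and of $SL_m(\bZ)$, $m\ge3$, are equivalent to metrics of negative type,
and that every group of polynomial growth which is not virtually abelian yields a counterexample to the Goemans-Linial conjecture.
\end{abstract}

\noindent
{\textit{Gaussian processes, negative type, nilpotent groups, bi-Lipschitz embeddings.}}\\
{\textit{MSC 60G15, MSC 43A35, MSC 30L05, MSC 22E25, MSC 20F65}}

\section{Introduction}

A Brownian motion indexed by a metric space $(M,\rho)$ is a centered Gaussian process with $\bE(Z_x-Z_y)^2=\rho(x,y)$.
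L\'evy constructed it on Euclidean spaces and on spheres \cite{Levy}, and its existence on other homogeneous spaces has been studied since the work of Gangolli \cite{G} and of Faraut and Harzallah \cite{FH}.
The metrics for which it exists are said to be of negative type.
They also appear in machine learning, as the metrics whose exponential kernels are all positive definite \cite{FLH},
and in combinatorial optimization, as the feasible points of the Goemans-Linial relaxation of Sparsest Cut (see \cite{KV}, \cite{LN}, \cite{NY}).

The property is fragile. It fails on projective planes \cite{G}, on quaternionic hyperbolic planes \cite{FH}, and even on the flat cylinder \cite{Venet}.
This leads to the problem considered here:
{\em is the metric of a homogeneous space always bi-Lipschitz equivalent to a metric of negative type?}

A process with $\bE(Z_x-Z_y)^2$ comparable to $\rho(x,y)$ is often easy to find. On doubling spaces this is Assouad's theorem \cite{Assouad}.
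The difficulty is that $\bE(Z_x-Z_y)^2$ must also satisfy the triangle inequality.
Lee and Moharrami \cite{LM} showed that this second requirement cannot always be met when the first one is.

The usual way to meet both is to embed the space in $L^1$.
This works for Euclidean and real hyperbolic spaces, and so, at large scales, for all symmetric spaces of rank one \cite{BS}.
It is impossible for the Heisenberg group \cite{CK}, and indeed for every nonabelian simply connected nilpotent group \cite{EGLNN}.
Nevertheless, Lee and Naor \cite{LN} found an explicit equivalent metric of negative type on the Heisenberg groups.
Their theorem underlies the lower bound of Naor and Young for the Goemans-Linial relaxation \cite{NY}.
It also covers the Carnot groups of step two, which embed in products of Heisenberg groups and Euclidean spaces.
To our knowledge the problem has remained open in higher step, already for the Engel group, and in higher rank, already for $SL_3(\bR)/SO(3)$.

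We answer the question affirmatively for all homogeneous Riemannian and sub-Riemannian manifolds, and for all doubling vertex-transitive graphs.
For nilpotent groups and for graphs the bounds are uniform, so the result has content for finite graphs as well.

Our starting point is the method of Kerkyacharian, Ogawa, Petrushev and Picard \cite{KOPP}.
They cut a covariance into Littlewood-Paley blocks, each of which is positive definite and lives at one scale, and they read the regularity of the process in the given metric from these blocks.
We run this analysis backwards and assemble a process from prescribed blocks.
Spectral blocks give no control of the triangle inequality.
We therefore use blocks of the form $K_t(x,y)=P(\tau(x,y)\le t)$, where $\tau$ is a {\em random metric}.
The triangle inequality is then automatic, and the work lies in making each block positive definite.
On nilpotent groups $\tau$ comes from the norms of Hebisch and Sikora \cite{HS}, taken with a random radius.

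Sections~\ref{sec:background} and \ref{sec:setting} contain the background on kernels and on homogeneous spaces.
The main result is stated and proved in Section~\ref{sec:main}.
Section~\ref{sec:examples} applies it to finitely generated groups and to positive matrices.
In Section~\ref{sec:local} one of our lemmas is used to show that small balls in a Riemannian manifold need no change of metric.

\section{Brownian motion on metric spaces: Background}\label{sec:background}

\subsection{Positive and negative definite kernels}

A real symmetric kernel $K$ on a set $M$ is {\em positive definite} (P.D.) if $\sum_{i,j}\alpha_i\alpha_jK(x_i,x_j)\ge0$ for all finite families $x_i\in M$, $\alpha_i\in\bR$.
A real symmetric kernel $\psi$ vanishing on the diagonal is {\em negative definite} (N.D.) if $\sum_{i,j}\alpha_i\alpha_j\psi(x_i,x_j)\le0$ whenever $\sum_i\alpha_i=0$.
The following are equivalent (see \cite{Schoenberg}, \cite{BCR}):
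\begin{itemize}
\item $\psi$ is N.D.;
\item $e^{-t\psi}$ is P.D. for every $t>0$;
\item $\psi(x,y)=\|b(x)-b(y)\|^2$ for some map $b$ into a Hilbert space;
\item $\psi(x,y)=\bE(Z_x-Z_y)^2$ for some centered Gaussian process.
\end{itemize}

\begin{definition}
A metric is of {\em negative type} if it is N.D.
For a metric space $(M,\rho)$ we denote by $\dist(M)\in[1,\infty]$ the infimum of the constants $C$ for which there is a metric $\psi$ of negative type on $M$ with
$\rho\le\psi\le C\rho$.
\end{definition}

The discrete metric, equal to $1$ off the diagonal, is of negative type.
Adding a multiple of it to a pulled-back metric gives the following observation.

\begin{remark}\label{rem:QI}
Suppose distinct points of $X$ are at distance at least $1$, and $X$ embeds quasi-isometrically in $M$.
Then $\dist(X)$ is bounded in terms of $\dist(M)$ and the constants of the embedding.
\end{remark}

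\subsection{Assembling a process from blocks}

Suppose that to each pair $x,y\in M$ we attach, symmetrically in $x$ and $y$, a random set of {\em admissible} scales $t>0$.
We assume that this set is a half-line, open or closed, with left endpoint $\tau(x,y)$, that $\tau(x,x)=0$, and that $\bE\tau(x,y)<\infty$.

\begin{lemma}\label{lem:blocks}
If $K_t(x,y):=P\big(t\hbox{ is admissible for }(x,y)\big)$ is P.D. for every $t>0$, then $\psi:=\bE\tau$ is N.D.
In particular, if $\tau$ is almost surely a metric, then $\psi$ is a metric of negative type.
\end{lemma}

\noindent
{\bf Proof.}
By Fubini's theorem $\psi=\int_0^\infty(1-K_t)\,dt$. Each $1-K_t$ is N.D., because $K_t$ is P.D. and $K_t(x,x)=1$. \qed

\medskip

The associated Gaussian process is a superposition of independent blocks with covariances $K_t/2$.

\section{Homogeneous spaces with a length structure}\label{sec:setting}

Here we describe the spaces under consideration and state the results from the literature that we need.

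\subsection{Manifolds and Lie groups}\label{subsec:Lie}

A {\em homogeneous sub-Riemannian manifold} is a quotient $M=G/G_o$ of a connected Lie group by a compact subgroup, equipped with a $G$-invariant bracket-generating distribution and a $G$-invariant inner product on that distribution.
The distance $\rho$ is the infimum of the lengths of horizontal curves. It is proper and geodesic.
Every connected homogeneous Riemannian manifold is of this form.
By the \v{S}varc-Milnor lemma, $M$ is quasi-isometric to $G$ with any left-invariant Riemannian metric.

When $M=G$, the structure is given by a Euclidean subspace $\Delta$ which generates the Lie algebra $\fg$.
Put $\Delta^0:=\{0\}$, $\Delta^1:=\Delta$ and $\Delta^{j+1}:=\Delta^j+[\Delta,\Delta^j]$ for $j\ge1$.
Choose subspaces $V_j$ with $\Delta^j=\Delta^{j-1}\oplus V_j$, and a Euclidean norm $|\cdot|$ for which $\fg=V_1\oplus\dots\oplus V_s$ is an orthogonal sum.
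For $x=\sum_jx_j$ and $r>0$ set
$$
\delta_rx:=\sum_jr^jx_j,\qquad |x|_r:=|\delta_r^{-1}x|.
$$
Then
\begin{equation}\label{mono}
|x|_{\lambda r}\le\lambda^{-1}|x|_r\quad\hbox{for }\lambda\ge1.
\end{equation}
If $G$ is simply connected and $[V_1,V_j]=V_{j+1}$ for all $j$, with $V_{s+1}=\{0\}$, then $G$ is a {\em Carnot group} and the $\delta_r$ are automorphisms.
The ball-box theorem \cite{NSW} states that
\begin{equation}\label{ballbox}
\rho(e,\exp x)\sim\max_j|x_j|^{1/j}
\end{equation}
for $x$ near $0$. In a Carnot group this holds for all $x$.

Let $T_m$ be the group of real upper triangular $m\times m$ matrices with positive diagonal, and let $U_m$ be its unipotent subgroup.
Part (a) of the next statement is due to Cornulier, and Part (b) to Guivarc'h \cite{Guivarch} and Osin \cite{Osin}. See \cite[Section 6]{Cornulier} for both.

\begin{proposition}\label{prop:triang}
$(a)$ Every connected Lie group is quasi-isometric to a closed connected subgroup $G$ of some $T_m$.

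$(b)$ For such a $G$, let $G^\infty=\exp\fg^\infty\subset U_m$ be the stable term of the lower central series.
Then $G/G^\infty$ is a simply connected nilpotent Lie group, and
$\rho_G(e,\exp x)\le C\log(2+|x|)$ for $x\in\fg^\infty$.
\end{proposition}

\subsection{Graphs}

Graphs are connected and locally finite, and carry the path metric. We write $B(x,r):=\{y:\rho(x,y)<r\}$.
A graph is {\em doubling with exponent $d$} if
\begin{equation}\label{doubling}
|B(x,2r)|\le2^d|B(x,r)|\quad\hbox{for all $x$ and all $r>0$.}
\end{equation}
We shall use the structure theorem of Tessera and Tointon \cite{TT}, which rests on \cite{BGT}.

\begin{proposition}\label{prop:TT}
For every $A\ge1$ there exist $n_0$ and $C$ with the following property.
Let $X$ be a vertex-transitive graph whose closed balls satisfy $|\overline B(x,3n)|\le A|\overline B(x,n)|$ for some integer $n\ge n_0$.
Then $\Aut X$ has a normal subgroup $\mathcal N$, with orbits of diameter at most $Cn$, such that the group induced by $\Aut X$ on the graph $X/\mathcal N$
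has vertex stabilizers of order at most $C$ and contains a nilpotent subgroup of index and step at most $C$.
\end{proposition}

\noindent
{\em Notation.}
The letters $c,C$ denote positive constants whose values can change from line to line, and $a\sim b$ means $cb\le a\le Cb$.
We write $x*y$ for the Baker-Campbell-Hausdorff product, so that $\exp x\exp y=\exp(x*y)$, and $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$.

\section{Main result}\label{sec:main}

\subsection{Main Theorem}

\begin{theorem}\label{MAIN}
$(a)$ Let $G$ be a simply connected nilpotent Lie group of dimension $n$ with a left-invariant Riemannian or sub-Riemannian distance $\rho$.
There is a left-invariant metric $\psi$ of negative type on $G$ such that
$$
\rho\le\psi\le C(n)\rho.
$$
If $G$ is a Carnot group, $\psi$ is also homogeneous of degree one under the dilations.

$(b)$ Every vertex-transitive graph $X$, finite or infinite, which is doubling with exponent $d$ satisfies $\dist(X)\le C(d)$.

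$(c)$ Every homogeneous Riemannian or sub-Riemannian manifold $M$ satisfies $\dist(M)<\infty$.
\end{theorem}

\begin{remark}\label{rem:inv}
If an amenable locally compact group acts continuously by isometries, we may average $g\mapsto\psi(gx,gy)$ with an invariant mean.
This makes $\psi$ invariant and preserves the bounds.
Invariance cannot be required in $(c)$ in general, since on a quaternionic hyperbolic plane every continuous invariant N.D. kernel is bounded \cite{FH}.
The doubling assumption cannot be dropped from $(b)$, since $\dist(X)\ge c\log|X|$ for a family of expanders.
The constants in the theorem are not explicit, and no claim is made about doubling spaces without symmetry.
\end{remark}

The proof begins with the construction of the blocks.

\subsection{Positive definite blocks on Lie groups}\label{subsec:PD}

The first lemma is a standard pseudodifferential estimate, and we include its short proof.
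For $\alpha>0$ and $u\in C_c^\infty(\bR^n)$ put
$$
\|u\|_{(\alpha)}^2:=\int|\hat u(\xi)|^2\langle\xi\rangle^{-n-\alpha}d\xi.
$$

\begin{lemma}\label{lem:pert}
Let $E_j(x,z)=F_j^0(x,z)+|z|^\alpha F_j^1(x,z,z/|z|)$, where $F_j^0$ and $F_j^1$ are smooth on $\bR^{2n}$ and $\bR^{2n}\times S^{n-1}$ respectively, are supported in fixed compact sets, and tend to $0$ in $C^\infty$ as $j\to\infty$.
Then, uniformly in real $u\in C_c^\infty(\bR^n)$,
$$
\Big|\iint E_j(x,y-x)u(x)u(y)\,dx\,dy\Big|\le o(1)\|u\|_{(\alpha)}^2.
$$
\end{lemma}

\noindent
{\bf Proof.}
Fix an integer $L>2n+\alpha$.
With a smooth dyadic partition of unity, cut the second term of $E_j$ into pieces supported where $|z|\sim2^{-l}$, $l\ge l_0$.
For $|\beta|,|\gamma|\le L$, the derivative $\partial_x^\beta\partial_z^\gamma$ of the $l$-th piece is bounded by $o(1)2^{l(|\gamma|-\alpha)}$, uniformly in $l$.
After integration by parts, its Fourier transform in $(x,z)$ is bounded by
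$o(1)2^{-l(n+\alpha)}\langle\eta\rangle^{-L}\langle2^{-l}\xi\rangle^{-L}$.
We sum over $l$ and add the smooth term to obtain
$$
|\hat E_j(\eta,\xi)|\le o(1)\langle\eta\rangle^{-L}\langle\xi\rangle^{-n-\alpha}
\le o(1)\langle\eta\rangle^{\nu-L}\langle\xi-\eta\rangle^{-\nu}\langle\xi\rangle^{-\nu},\qquad\nu:=\frac{n+\alpha}2.
$$
The integral in the statement equals $c\iint\hat E_j(\eta,\xi)\hat u(\xi-\eta)\hat u(-\xi)\,d\xi\,d\eta$.
Apply the Cauchy-Schwarz inequality in $\xi$ and use $L-\nu>n$. \qed

\medskip

We next fix a radial profile on $\bR^n$.
Let $\gamma(z):=c\exp(-1/(1-4|z|^2))$ for $|z|<1/2$ and $\gamma(z):=0$ otherwise, normalized by $\|\gamma\|_2=1$.
Let $w$ be the ordinary convolution of $\gamma$ with itself.
Then $w$ is smooth, radial and log-concave, it is positive exactly on the open unit ball, $w(0)=1$, and $\hat w\ge0$.
Put
$$
\phi(z):=(1+|z|)e^{-|z|}w(z),\qquad \kappa(|z|):=\phi(z)w(z/4).
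$$
The Fourier transform of $(1+|z|)e^{-|z|}$ is $c\langle\xi\rangle^{-n-3}$, and the odd part of $(1+r)e^{-r}$ is $r^3$ times an even entire function. Hence
\begin{equation}\label{phi}
\hat\phi(\xi)\ge c\langle\xi\rangle^{-n-3}\quad\hbox{and}\quad
\phi(z)=\phi_0(z)+|z|^3\phi_1(z),\quad\phi_0,\phi_1\in C_c^\infty(\bR^n).
\end{equation}
The function $\kappa$ is continuous and non-increasing, it vanishes on $[1,\infty)$, and $0\le1-\kappa(\sigma)\le C\sigma^2$.
There is therefore a random variable $S\in(0,1)$ with
\begin{equation}\label{S}
P(S\ge\sigma)=\kappa(\sigma)\quad\hbox{and}\quad\bE(1/S)<\infty.
\end{equation}
The singularity of $\phi$ at the origin is deliberate. It produces the lower bound in (\ref{phi}), which lets positive definiteness survive a small change of the group law.

\begin{proposition}\label{prop:PD}
There is $\eps(n)>0$ with the following property.
Let $G$ be a Lie group of dimension $n$, and let $|\cdot|$ be a Euclidean norm on $\fg$ such that
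$|[x,y]|\le\eps(n)|x||y|$ and $\exp$ is injective on $\{|x|\le7\}$.
Define $\kappa_G(\exp x):=\kappa(|x|)$ for $|x|\le1$, and $\kappa_G:=0$ elsewhere.
Then the kernel $\kappa_G(p^{-1}q)$ is P.D. on $G$.
\end{proposition}

\noindent
{\bf Proof.}
It is enough to take a sequence of such groups $G=G_j$, with brackets of norm tending to $0$, and to prove the assertion for large $j$.
Identify $\fg$ isometrically with $\bR^n$.
On $\{|x|,|y|\le3\}$ we have $x*y\to x+y$ in $C^\infty$, and in particular $|x*y|\le7$ there.
Let $dg$ be the right Haar measure, normalized so that its density $J_j$ in exponential coordinates equals $1$ at the origin.
Then $J_j\to1$ uniformly on $\{|x|\le7\}$.

{\em Step 1: Localization.}
Put $\chi(x):=4^{-n/2}\gamma(x/4)$, and transfer it to a function $\chi_G$ on $G$ which vanishes outside $\exp\{|x|<2\}$.
The kernel
$$
W(p,q):=\int_G\chi_G(gp)\chi_G(gq)\,dg
$$
is symmetric and left-invariant. On $\{|z|\le3\}$,
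$$
w_j(z):=W(e,\exp z)=\int\chi(x)\chi(x*z)J_j(x)\,dx\longrightarrow w(z/4)>0\quad\hbox{in }C^\infty.
$$
Hence for $|z|\le1$ we can write $\kappa(|z|)/w_j(z)=a_j(z)\phi(z)$, where $a_j\to1$ in $C^\infty(\bR^n)$.
Let $\kappa'_G$ be the function $a_j\phi$, transferred to $G$ in the same way as $\kappa_G$.
Then $\kappa'_G(p^{-1}q)$ is symmetric, and
$$
\kappa_G(p^{-1}q)=W(p,q)\kappa_G'(p^{-1}q)=\int_G\chi_G(gp)\chi_G(gq)\,\kappa'_G\big((gp)^{-1}gq\big)\,dg.
$$
So it suffices to prove that
$$
K_j(x,y):=(a_j\phi)\big((-x)*y\big)
$$
is P.D. on the ball $\{|x|<2\}$.

{\em Step 2: Perturbation.}
Since $(-x)*x=0$, we have $(-x)*y=Q_j(x,y)(y-x)$, where the matrices $Q_j$ tend to the identity in $C^\infty$ on $\{|x|,|y|\le3\}$.
Take $\zeta\in C_c^\infty(\{|x|<3\})$ equal to $1$ on $\{|x|\le2\}$.
By (\ref{phi}), the function
$E_j(x,z):=\zeta(x)\zeta(x+z)[K_j(x,x+z)-\phi(z)]$
satisfies the hypotheses of Lemma~\ref{lem:pert} with $\alpha=3$ and
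\begin{align*}
F_j^0(x,z)&=\zeta(x)\zeta(x+z)\big[(a_j\phi_0)(Q_jz)-\phi_0(z)\big],\\
F_j^1(x,z,\theta)&=\zeta(x)\zeta(x+z)\big[(a_j\phi_1)(Q_jz)\,|Q_j\theta|^3-\phi_1(z)\big],
\end{align*}
where $Q_j=Q_j(x,x+z)$. Together with the lower bound in (\ref{phi}), this gives
$$
\iint K_j(x,y)u(x)u(y)\,dx\,dy\ge(c-o(1))\|u\|_{(3)}^2,\qquad u\in C_c^\infty(\{|x|<2\}).
$$
As $K_j$ is continuous, it is P.D. on this ball for large $j$. \qed

\medskip

The triangle inequality will come from the next lemma.
The case of Carnot groups is the theorem of Hebisch and Sikora \cite{HS}. The parameter $\beta$ is needed for general Lie groups.
We use the notation of \S\ref{subsec:Lie}.

\begin{lemma}\label{lem:HS}
There is an absolute constant $\eps_0>0$ with the following property.
Let $r_1,r_2>0$, $r:=r_1+r_2$ and $\beta\ge0$. Suppose that for all $x,y\in\fg$
\begin{equation}\label{small}
|[x,y]|_r\le\eps_0|x|_r|y|_r\quad\hbox{and}\quad|[x,y]_1|_r\le\beta\eps_0|x|_r|y|_r.
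\end{equation}
If $|x|_{r_1}\le\sigma$ and $|y|_{r_2}\le\sigma$, where $\sigma\le1$, then $|x*y|_r\le\sigma(1+\beta r_1r_2/r^2)$.
\end{lemma}

\noindent
{\bf Proof.}
In this proof $|\cdot|$ stands for $|\cdot|_r$, and $x':=x-x_1$.
Put $t:=r_1/r$ and $\theta:=t(1-t)$. Then $x=\delta_tu$ and $y=\delta_{1-t}v$ with $|u|,|v|\le\sigma$.

In Dynkin's form of the series for $R:=x*y-x-y$, every nonzero term is an iterated bracket ending in $\pm[x,y]$.
Thus $R=\frac12[x,y]+[x,X]+[y,Y]$ with $|X|+|Y|\le C|[x,y]|$.
For $\eps_0\le1/2$ small enough it follows that
$$
|R|\le|[x,y]|\quad\hbox{and}\quad|R_1|\le\beta|x||y|\le\beta\theta\sigma.
$$
Set $a:=|u_1-v_1|$, $b:=|u'|+|v'|$ and $\mu:=t|u'|+(1-t)|v'|\le b$.
From
$$
[x,y]=\theta[u_1,v_1-u_1]+[x',y]+[x_1,y']
$$
we get $|R|\le\frac\theta2(a+b)$.
Also $|x'|+|y'|\le t^2|u'|+(1-t)^2|v'|=\mu-\theta b$. Hence
$$
|x'+y'+R'|^2\le\Big(\mu+\frac\theta2(a-b)_+\Big)^2\le\mu^2+\theta b(a-b)_++\frac{\theta^2a^2}4
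\le t|u'|^2+(1-t)|v'|^2+\theta a^2.
$$
On the other hand,
$$
|x_1+y_1|^2=t|u_1|^2+(1-t)|v_1|^2-\theta a^2.
$$
Adding the last two displays gives $|x+y+R'|\le\sigma$. Therefore $|x*y|\le\sigma+|R_1|\le\sigma(1+\beta\theta)$. \qed

\subsection{Proof of Part (a) of Theorem~\ref{MAIN}}\label{subsec:proof-a}

Let $F$ be the free nilpotent Lie group of rank $\dim\Delta$ and of the same step as $G$.
It is a Carnot group, and for a given $n$ there are finitely many possibilities for it.
Let $\pi:F\to G$ be the homomorphism whose differential, also denoted by $\pi$, maps the first layer of $\ff$ isometrically onto $\Delta$.
Horizontal curves lift, so
\begin{equation}\label{quot}
\rho(e,g)=\min\{\rho_F(e,f):\pi(f)=g\}.
\end{equation}
Multiplying the auxiliary norm $|\cdot|$ on $\ff$ by a large constant, we arrange that $|[x,y]|\le\eps|x||y|$ with $\eps:=\min(\eps_0,\eps(n))$.
Since the dilations are automorphisms, every norm $|\cdot|_t$ satisfies the same inequality. In particular (\ref{small}) holds in $\ff$ with $\beta=0$.

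With $S$ as in (\ref{S}), we call $t$ admissible for $(p,q)\in G\times G$ if
$$
p^{-1}q=\pi(\exp x)\quad\hbox{for some $x\in\ff$ with }|x|_t\le S.
$$
This condition is symmetric and left-invariant, and by (\ref{mono}) it is monotone in $t$.
By Lemma~\ref{lem:HS}, the endpoint $\tau$ satisfies the triangle inequality.
By (\ref{mono}), (\ref{ballbox}) and (\ref{quot}),
\begin{equation}\label{tau-a}
c\rho\le\tau\le C\rho/S,
\end{equation}
with constants depending only on $n$.

Now consider the quotient norm $\|z\|_t:=\min\{|x|_t:\pi(x)=z\}$ on $\fg$.
It is Euclidean, and taking minimal lifts shows that $\|[z,z']\|_t\le\eps\|z\|_t\|z'\|_t$.
The exponential map of $G$ is bijective, and
$$
P\big(t\hbox{ is admissible for }(p,q)\big)=\kappa\big(\|\log(p^{-1}q)\|_t\big).
$$
By Proposition~\ref{prop:PD} this kernel is P.D. for every $t>0$.
Lemma~\ref{lem:blocks}, (\ref{S}) and (\ref{tau-a}) show that a multiple of $\bE\tau$ is the required metric.
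If $G$ is a Carnot group, then $\pi$ commutes with the dilations, so $\tau$ is homogeneous. \qed

\begin{remark}\label{rem:Carnot}
For a Carnot group the same proof works with $F=G$. For any norm on $\fg$ with orthogonal layers and sufficiently small bracket, it gives the metric
$$
\psi(e,\exp x)=\bE\,\inf\{t>0:|x|_t\le S\}.
$$
\end{remark}

\subsection{Discretization and gluing}

The following proposition allows us to treat small and large scales separately.

\begin{proposition}\label{prop:glue}
Let $(X,\rho)$ be a metric space, $r>0$ and $A\ge1$. Assume that

$(i)$ a ball of radius $2r$ contains at most $A$ points of any $r$-separated set;

$(ii)$ $\dist(B(x,3r))\le A$ for every $x\in X$;

$(iii)$ there is a N.D. kernel $\psi$ on $X$ such that
$$
A^{-1}\rho-Ar\le\psi\le A\rho+Ar\quad\hbox{and}\quad\psi(x,z)\le\psi(x,y)+\psi(y,z)+Ar.
$$
Then $\dist(X)\le C(A)$.
\end{proposition}

\noindent
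{\bf Proof.}
By scaling we may take $r=1$. Write $\bar\rho:=\min(\rho,1)$.
The {\em defect} of a kernel $\Psi$ is $\Psi(x,z)-\Psi(x,y)-\Psi(y,z)$.

Let $\{x_i\}$ be a maximal $1$-net, and normalize the functions $(2-\rho(\cdot,x_i))_+$ to a partition of unity $\{\chi_i\}$.
At each point at most $A$ of the $\chi_i$ are nonzero and one of them is at least $1/A$. Moreover $|\chi_i(x)-\chi_i(y)|\le C\bar\rho(x,y)$.

{\em Step 1: A bounded metric with a strict triangle inequality.}
Choose metrics $\psi_i$ of negative type on $B(x_i,3)$ with $\rho\le\psi_i\le2A\rho$.
There are unit vectors $\Phi_i(x)$ with $\langle\Phi_i(x),\Phi_i(y)\rangle=e^{-\psi_i(x,y)}$.
The kernel $s_i:=1-e^{-\psi_i}$ is a metric on $B(x_i,3)$, and $s_i\sim\bar\rho$.
Extend $\chi_i\Phi_i$ by zero and put
$$
\Psi(x,y):=\sum_i\|(\chi_i\Phi_i)(x)-(\chi_i\Phi_i)(y)\|^2
=\sum_i\big[(\chi_i(x)-\chi_i(y))^2+2\chi_i(x)\chi_i(y)s_i(x,y)\big].
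$$
Then $\Psi$ is N.D. and $\Psi\le C\bar\rho$.
Also $\Psi\ge c\bar\rho$: take $i$ with $\chi_i(x)\ge1/A$, and use the first summand if $\chi_i(y)\le1/(2A)$ and the second one otherwise.

We claim that the defect of $\Psi$ is at most $C\bar\rho(x,y)\bar\rho(y,z)$. At most $3A$ indices contribute.
The defect of the first summand is $2(\chi_i(x)-\chi_i(y))(\chi_i(y)-\chi_i(z))$, which obeys the bound.
For the second summand we may assume $\chi_i(x)\chi_i(z)\ne0$.
If $y\notin B(x_i,3)$, then $\bar\rho(x,y)=\bar\rho(y,z)=1$ and the bound is trivial.
Otherwise the triangle inequality for $s_i$ bounds the defect by
$$
2\chi_i(x)\big(\chi_i(z)-\chi_i(y)\big)s_i(x,y)+2\chi_i(z)\big(\chi_i(x)-\chi_i(y)\big)s_i(y,z),
$$
and the claim follows.

Consequently, for a large constant $C_1$,
$$
1+C_1\Psi(x,z)\le\big(1+C_1\Psi(x,y)\big)\big(1+C_1\Psi(y,z)\big).
$$
The kernel $h:=1-(1+C_1\Psi)^{-1}=\int_0^\infty e^{-t}(1-e^{-tC_1\Psi})\,dt$ is N.D., and it satisfies
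\begin{equation}\label{slack}
h\sim\bar\rho,\qquad h(x,z)\le h(x,y)+h(y,z)-h(x,y)h(y,z).
\end{equation}

{\em Step 2: Smoothing the kernel $\psi$.}
Write $\psi(x,y)=\|b(x)-b(y)\|^2$, and set
$$
\tilde b(x):=\sum_i\chi_i(x)b(x_i),\qquad\tilde\psi(x,y):=\|\tilde b(x)-\tilde b(y)\|^2.
$$
Introduce the seminorm $\|v\|_*:=\sup_{q,q'\in X}|\langle v,b(q)-b(q')\rangle|$, which may take the value $\infty$.
By convexity it also dominates $|\langle v,\tilde b(q)-\tilde b(q')\rangle|$.
From
$$
2\langle b(p)-b(p'),b(q)-b(q')\rangle=\psi(p,q')-\psi(p',q')+\psi(p',q)-\psi(p,q)
$$
and (iii) we get $\|b(p)-b(p')\|_*\le C(1+\rho(p,p'))$.
Hence $\|\tilde b(x)-b(x)\|_*\le C$, and so $|\tilde\psi-\psi|\le C$.
If $\rho(x,y)<1$, then the identity
$\tilde b(x)-\tilde b(y)=\sum_i(\chi_i(x)-\chi_i(y))(b(x_i)-b(x))$
gives
\begin{equation}\label{Lip}
\|\tilde b(x)-\tilde b(y)\|+\|\tilde b(x)-\tilde b(y)\|_*\le C\rho(x,y).
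\end{equation}

The defect of $\tilde\psi$ equals $2\langle\tilde b(x)-\tilde b(y),\tilde b(y)-\tilde b(z)\rangle$, and it is at most $C\bar\rho(x,y)\bar\rho(y,z)$.
Indeed, if both $\rho(x,y)$ and $\rho(y,z)$ are at least $1$, this follows from (iii) and $|\tilde\psi-\psi|\le C$.
If exactly one is less than $1$, use the seminorm in (\ref{Lip}). If both are, use the norm in (\ref{Lip}).

By (\ref{slack}), the N.D. kernel $\tilde\psi+C_2h$ satisfies the triangle inequality when $C_2$ is large.
It is at most $C\rho$, and at least $\max(A^{-1}\rho-C,\,c\bar\rho)\ge c\rho$. \qed

\subsection{Proof of Part (b) of Theorem~\ref{MAIN}}

The main step concerns discrete nilpotent groups, which may have torsion.
Their geometry changes only at a bounded number of scales, a phenomenon familiar from \cite{BT} and \cite{EH}.
We prove the version that we need and apply Proposition~\ref{prop:glue} once at each change.

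\begin{proposition}\label{prop:nil}
If $\Gamma$ is a nilpotent group of step at most $s$, with the word metric of a set of $k$ generators, then $\dist(\Gamma)\le C(k,s)$.
\end{proposition}

\noindent
{\bf Proof.}
All constants depend only on $k$ and $s$.
Let $F$ be the free Carnot group of rank $k$ and step $s$, and let $X_1,\dots,X_k$ be an orthonormal basis of its first layer. Write $|g|:=\rho_F(e,g)$.
The elements $\exp X_i$ generate a cocompact lattice $F_\bZ$, which is a free nilpotent group, and its word length is comparable to $|\cdot|$.
We have $\Gamma=F_\bZ/\Lambda$ for a normal subgroup $\Lambda$ of $F_\bZ$. We may therefore replace the word metric by
$$
\rho_\Gamma(x\Lambda,y\Lambda):=\min_{\lambda\in\Lambda}|x^{-1}y\lambda|.
$$
Let $B_\Gamma(r)$ be the open ball of radius $r$ about the identity.
An $r$-separated subset of $B_\Gamma(2r)$ lifts to an $r$-separated subset of a ball of radius $2r$ in $F$.
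So hypothesis (i) of Proposition~\ref{prop:glue} holds in $\Gamma$ at all scales.

We construct inductively closed connected normal subgroups $L_j\subset F$ of dimension $j$, and radii $r_j\ge1$, such that

\smallskip
$(A_j)$ every $l\in L_j$ can be written as $l=\lambda l'$ with $\lambda\in\Lambda\cap L_j$ and $|l'|\le Cr_j$;

$(B_j)$ $\dist(B_\Gamma(3r_j))\le C$.
\smallskip

\noindent
The constants may grow at each step, but there are at most $\dim F$ steps.
We start with $L_0:=\{e\}$ and $r_0:=1$. On $B_\Gamma(3)$ the metric is comparable to the discrete one, so $(B_0)$ holds.

Given $L_j$, let $\pi:F\to G_j:=F/L_j$ be the projection, and let $|\cdot|_j$ be the quotient sub-Riemannian length on $G_j$.
By $(A_j)$, for $g\in F_\bZ$,
\begin{equation}\label{rough}
\inf_{\lambda\in\Lambda}|\pi(g\lambda)|_j\le\rho_\Gamma(\Lambda,g\Lambda)\le\inf_{\lambda\in\Lambda}|\pi(g\lambda)|_j+Cr_j.
\end{equation}
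Let $R\in[0,\infty]$ be the infimum of $|z|_j$ over $z\in\pi(\Lambda)\setminus\{e\}$.
Lift each $x\in B_\Gamma(R/4)$ to $\tilde x\in F_\bZ$ with $|\tilde x|<R/4$.
For $g=\tilde x^{-1}\tilde y$ we have $|\pi(g)|_j<R/2$, so the infimum in (\ref{rough}) equals $|\pi(g)|_j$.
Thus $x\mapsto\pi(\tilde x)$ maps $B_\Gamma(R/4)$ into $G_j$ and changes distances by at most $Cr_j$.
Pulling back the metric from Part (a) gives hypothesis (iii) of Proposition~\ref{prop:glue} with $r=r_j$, and $(B_j)$ gives hypothesis (ii). Hence
\begin{equation}\label{next}
\dist(B_\Gamma(R/4))\le C.
\end{equation}
If $R=\infty$, the proof is finished. This happens at the latest when $j=\dim F$.

Suppose $R<\infty$, and put $r_{j+1}:=\max(r_j,R/12)$. Then $(B_{j+1})$ follows from $(B_j)$ and (\ref{next}).
Choose $z\in\pi(\Lambda)\setminus\{e\}$ with $|z|_j\le R+1$.
As long as $z$ fails to commute with some $\pi(\exp X_i)$, replace it by their commutator, which again lies in $\pi(\Lambda)$.
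After fewer than $s$ replacements we reach an element $z\in\pi(\Lambda)\setminus\{e\}$ that commutes with all $\pi(\exp X_i)$ and satisfies $|z|_j\le Cr_{j+1}$.
Since $\exp$ is injective, $\operatorname{Ad}z$ fixes the generators $\pi(X_i)$, so $z$ is central in $G_j$. Define
$$
L_{j+1}:=\pi^{-1}\{z^t:t\in\bR\}.
$$
It remains to check $(A_{j+1})$. Let $\lambda_0\in\Lambda$ be a preimage of $z$.
Let $l\in L_{j+1}$, with $\pi(l)=z^{m+t}$, $m\in\bZ$, $0\le t<1$.
Applying (\ref{ballbox}) to a shortest lift of $z$, we find a lift $l''$ of $z^t$ with $|l''|\le C|z|_j$.
Then $l\in\lambda_0^mL_jl''$, and $(A_j)$ gives $l=\lambda_0^m\lambda l'l''$ with $\lambda_0^m\lambda\in\Lambda\cap L_{j+1}$ and $|l'l''|\le Cr_{j+1}$. \qed

\medskip

Now let $X$ be a vertex-transitive graph satisfying (\ref{doubling}). Here ``bounded'' means bounded in terms of $d$.
Taking $r=1$ in (\ref{doubling}) shows that the degree is bounded.
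Apply Proposition~\ref{prop:TT} with $A=4^d$ and $n=n_0$.
The projection $X\to X/\mathcal N$ changes distances by a bounded amount, and $X/\mathcal N$ has bounded degree.
A nilpotent group $\Gamma$ of bounded step acts on $X/\mathcal N$ with at most $C$ orbits and with stabilizers of order at most $C$.

By the \v{S}varc-Milnor lemma, the elements that move a base vertex by at most $2C+1$ generate $\Gamma$, and the orbit map is a quasi-isometry with bounded constants.
The number of these generators is bounded.
Proposition~\ref{prop:nil} and Remark~\ref{rem:QI} give $\dist(X)\le C(d)$. \qed

\subsection{Proof of Part (c) of Theorem~\ref{MAIN}}

\subsubsection{Small scales}

\begin{proposition}\label{prop:small}
Let $G$ be a connected Lie group with a left-invariant sub-Riemannian distance $\rho$.
Then $G$ has a metric $\psi$ of negative type with $\psi\sim\min(\rho,1)$.
\end{proposition}

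\noindent
{\bf Proof.}
We use the notation of \S\ref{subsec:Lie}. Let $b$ be the norm of the bracket with respect to $|\cdot|$.
For $0<r\le1$ we have $|x|\le r|x|_r$. Together with $[V_i,V_j]\subset\Delta^{i+j}$, this gives
$$
|[x,y]|_r\le sb\,|x|_r|y|_r\quad\hbox{and}\quad|[x,y]_1|_r\le rb\,|x|_r|y|_r.
$$
Multiply the norm by a constant so large that $sb\le\min(\eps_0,\eps(\dim G))$ and $\exp$ is injective on $\{|x|\le7\}$.
Then Proposition~\ref{prop:PD} applies to every $|\cdot|_r$ with $r\le1$, and (\ref{small}) holds with $\beta=r$.

Call $t$ admissible for $(p,q)$ if $t\ge\log2$, or if $t<\log2$ and $p^{-1}q=\exp x$ with $|x|_{e^t-1}\le S$.
The blocks $K_t$ are P.D., by Proposition~\ref{prop:PD} for $t<\log2$ and trivially otherwise.

Suppose $|x|_{r_1}\le S$, $|y|_{r_2}\le S$ and $r=r_1+r_2\le1$.
By Lemma~\ref{lem:HS}, $|x*y|_r\le S(1+r_1r_2/r)$, and then (\ref{mono}) gives $|x*y|_{r+r_1r_2}\le S$.
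Since $1+r+r_1r_2=(1+r_1)(1+r_2)$, the endpoint $\tau$ satisfies the triangle inequality.

Finally, put $N(\exp x):=\inf\{r:|x|_r\le1\}$ for $|x|\le1$, and $N:=1$ elsewhere.
Then $N\sim\min(\rho(e,\cdot),1)$ by (\ref{ballbox}), and $N\log2\le\tau(e,\cdot)\le N/S$ by (\ref{mono}).
Lemma~\ref{lem:blocks} completes the proof. \qed

\subsubsection{Large scales in the triangular group}

For $g\in T_m$, $m\ge2$, let $\ell(g):=\log\max(\|g\|,\|g^{-1}\|)$, with the operator norm. This function is subadditive.

\begin{proposition}\label{prop:T}
There is a N.D. kernel $\psi$ on $T_m$ such that
$$
c\,\ell(x^{-1}y)-C\le\psi(x,y)\le C\ell(x^{-1}y)+C\quad\hbox{and}\quad\psi(x,z)\le\psi(x,y)+\psi(y,z)+1.
$$
\end{proposition}

\noindent
{\bf Proof.}
Give $\bR^m$ the maximum norm, and for $a\in\bR^m$ let $e^a$ be the diagonal matrix with entries $e^{a_i}$.
We write $x=ue^a$ and $y=ve^b$ with $u,v\in U_m$.

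{\em Step 1: Metrics on $U_m$.}
The group $U_m$ is a Carnot group whose layers are the superdiagonals.
Let $D$ be the metric of negative type given by Remark~\ref{rem:Carnot} for a large multiple of the Hilbert-Schmidt norm.
For $H\in\bR^m$ put $D_H(u,v):=D(e^{-H}ue^H,e^{-H}ve^H)$.
Conjugation by $e^H$ multiplies each entry of $\log u$ by a positive factor at most $e^{2|H|}$. By (\ref{mono}),
\begin{equation}\label{DH}
D_H\le e^{2|H-H'|}D_{H'}.
\end{equation}
Set $L:=\log^+D_a(u,v)$.
We have $x^{-1}y=ge^{b-a}$ with $g:=e^{-a}u^{-1}ve^a\in U_m$. Hence $|a-b|\le\ell(x^{-1}y)$ and $|\ell(x^{-1}y)-\ell(g)|\le|a-b|$.
Since $\exp$ and $\log$ are polynomial on $U_m$, we also have $1+\ell(g)\sim1+L$. Therefore
\begin{equation}\label{ell}
1+\ell(x^{-1}y)\sim1+|a-b|+L.
\end{equation}

{\em Step 2: The blocks.}
Let $f(r):=\cos(\pi r/2)$ on $[-1,1]$ and $f:=0$ elsewhere, and put $f_t(H):=t^{-m/2}\prod_if(H_i/t)$. Define
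$$
K_t(x,y):=\int_{\bR^m}f_t(H-a)f_t(H-b)\exp\big(-e^{-11t}D_H(u,v)\big)\,dH.
$$
This kernel is P.D., because each $D_H$ is N.D.
The function $v_0(h):=\int f_1(H)f_1(H-h)\,dH$ is even and log-concave, it is positive exactly when $|h|<2$, and $0\le1-v_0(h)\le C|h|^2$.

{\em Step 3: A coupling.}
For $-2<h<2$ let $\mu_h$ be the probability measure on $\bR$ with density proportional to $f(r)f(r-h)$.
Let $q(h,\omega)\in[-1,1]$ be its quantile of order $\omega\in(0,1)$.
If $h<h'$ and $r<r'$, the log-concavity of $f$ gives
$$
f(r'-h')f(r-h)\ge f(r-h')f(r'-h).
$$
So the family $\mu_h$ has monotone likelihood ratio, and $q(\cdot,\omega)$ is non-decreasing.
A translation shows that $q(h,\omega)-h=q(-h,\omega)$, which is non-increasing in $h$. Thus $q(\cdot,\omega)$ is $1$-Lipschitz.

Let $\omega_0,\dots,\omega_m$ be uniform on $(0,1)$ and let $Y$ be a standard exponential variable, all independent.
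On the convex set $\{|a-b|<2t\}$ define $\Xi(a,b,t)\in\bR^m$ by
$$
\Xi_i(a,b,t):=a_i+t\,q\big((b_i-a_i)/t,\omega_i\big).
$$
Its density is $f_t(H-a)f_t(H-b)/v_0((b-a)/t)$. It is symmetric in $a$ and $b$, and
\begin{equation}\label{Xi}
|\Xi(a,b,t)-a|\le t,\qquad|\Xi(a,b',t')-\Xi(a,b,t)|\le|b'-b|+3|t'-t|.
\end{equation}
The set $\Omega:=\{v_0>\omega_0\}$ is an open symmetric convex neighborhood of $0$ contained in $(-2,2)^m$.
Call $t$ admissible for $(x,y)$ if
$$
b-a\in t\Omega\quad\hbox{and}\quad D_{\Xi(a,b,t)}(u,v)\le Ye^{11t}.
$$
This event has probability $K_t(x,y)$. By (\ref{DH}) and (\ref{Xi}) it increases with $t$.

{\em Step 4: The triangle inequality.}
Let $z=v'e^{b'}$. Suppose $t_1$ is admissible for $(x,y)$ and $t_2$ for $(y,z)$, and put $t:=t_1+t_2+1$.
By convexity $b'-a\in t\Omega$.
For $H:=\Xi(a,b',t)$, (\ref{Xi}) gives $|H-\Xi(a,b,t_1)|\le2t_2+3(t_2+1)\le5(t_2+1)$. By (\ref{DH}),
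$$
D_H(u,v)\le Ye^{11t_1+10(t_2+1)}\le Ye^{11t-1}.
$$
By symmetry $D_H(v,v')\le Ye^{11t-1}$, and so $D_H(u,v')\le Ye^{11t}$.
Thus $t$ is admissible for $(x,z)$, which proves $\tau(x,z)\le\tau(x,y)+\tau(y,z)+1$.

{\em Step 5: The size of $\tau$.}
By (\ref{DH}) and (\ref{Xi}), $e^{-2t}D_a\le D_{\Xi(a,b,t)}\le e^{2t}D_a$.
If $\|\cdot\|_\Omega$ denotes the gauge of $\Omega$, it follows that
$$
\max\Big(\frac{|a-b|}2,\frac{L-|\log Y|}{13}\Big)\le\tau(x,y)\le\|b-a\|_\Omega+\frac{L+|\log Y|}9.
$$
Here $\bE|\log Y|<\infty$ and $\bE\|h\|_\Omega=\int_0^\infty(1-v_0(h/t))\,dt\le C|h|$.
By (\ref{ell}) and Lemma~\ref{lem:blocks}, $\psi:=\bE\tau$ has the stated properties. \qed

\subsubsection{End of the proof}

Let $M=G/G_o$, with base point $o$. We check the hypotheses of Proposition~\ref{prop:glue} for a small $r$ and a large $A$.
Hypothesis (i) holds because $M$ is proper and homogeneous.

For (ii), pull the distribution of $M$ back to $G$.
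The result is left-invariant and bracket-generating, and we give it a left-invariant inner product.
The projection $G\to M$ is then Lipschitz.
A smooth local section near $o$ sends horizontal curves to horizontal curves, so it is Lipschitz on $B(o,3r)$ for small $r$.
It is therefore a bi-Lipschitz embedding of this ball onto a bounded subset of $G$.
Proposition~\ref{prop:small} and homogeneity give (ii).

For (iii), by Proposition~\ref{prop:triang} the space $M$ is quasi-isometric to a closed connected subgroup $G_1\subset T_m$.
Let $\pi:G_1\to N:=G_1/G_1^\infty$ be the projection. Denote by $|g|$ a left-invariant Riemannian length on $G_1$, and by $|\pi(g)|$ the quotient length. We claim that
\begin{equation}\label{embed}
1+|g|\sim1+|\pi(g)|+\ell(g),\qquad g\in G_1.
\end{equation}
We have $|\pi(g)|\le|g|$, and $\ell(g)\le C(1+|g|)$ by subadditivity.
Conversely, write $g=g_0\exp x$ with $|g_0|=|\pi(g)|$ and $x\in\fg_1^\infty$.
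Since $\log$ is polynomial on $U_m$, Proposition~\ref{prop:triang}\,(b) gives
$$
|\exp x|\le C\big(1+\ell(\exp x)\big)\le C\big(1+\ell(g_0)+\ell(g)\big)\le C\big(1+|\pi(g)|+\ell(g)\big).
$$
This proves (\ref{embed}).

Now take the metric on $N$ from Part (a) and the kernel on $T_m$ from Proposition~\ref{prop:T}. Pull both back to $M$ through $G_1$ and add them.
By (\ref{embed}) the sum satisfies (iii). Proposition~\ref{prop:glue} gives $\dist(M)<\infty$. \qed

\section{The examples of discrete groups and positive matrices}\label{sec:examples}

\subsection{Word metrics}

\begin{corollary}\label{cor:groups}
The word metric of each of the following groups is bi-Lipschitz equivalent to a metric of negative type:

$(a)$ virtually polycyclic groups, and in particular finitely generated groups of polynomial growth;

$(b)$ cocompact lattices in connected Lie groups;

$(c)$ $SL_m(\bZ)$ for $m\ge3$.

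\noindent
In case $(a)$ the new metric can be taken left-invariant.
\end{corollary}

\noindent
{\bf Proof.}
Each of these groups embeds quasi-isometrically in a connected Lie group.
For (b) this is the \v{S}varc-Milnor lemma, and for (c) it is proved in \cite{LMR}.
A virtually polycyclic group has a subgroup of finite index which is a cocompact lattice in a connected solvable Lie group \cite{Rag}, and groups of polynomial growth are virtually nilpotent \cite{Gromov}.
Now apply Theorem~\ref{MAIN}\,(c) and Remarks~\ref{rem:QI} and \ref{rem:inv}. \qed

\medskip

The Goemans-Linial conjecture asserted that metrics of negative type embed in $L^1$ with bounded distortion.
It was disproved in \cite{KV}, and the Heisenberg group gives a doubling counterexample \cite{LN}, \cite{CK}.
By \cite{EGLNN}, a simply connected nilpotent Lie group that embeds quasi-isometrically in $L^1$ is abelian.
Combining this with Theorem~\ref{MAIN}\,(a), Corollary~\ref{cor:groups} and the Malcev completion, we obtain the following.

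\begin{corollary}
Let $G$ be a nonabelian simply connected nilpotent Lie group, or a finitely generated group of polynomial growth which is not virtually abelian.
Then $G$ carries a left-invariant metric of negative type, equivalent to its length or word metric, which admits no bi-Lipschitz embedding in $L^1$.
\end{corollary}

\subsection{Positive matrices}

The positive definite $m\times m$ matrices with the distance $\rho(A,B)=\|\log(A^{-1/2}BA^{-1/2})\|_{HS}$ form a homogeneous Riemannian manifold.
By Theorem~\ref{MAIN}\,(c) they carry a metric $\psi\sim\rho$ for which Brownian motion exists.
In particular $e^{-\lambda\psi(A,B)}$ is a covariance for every $\lambda>0$.

\section{Fractional Brownian motion on small balls}\label{sec:local}

In their work on persistence, Aurzada and Helmer \cite{AH} need fractional Brownian motion to exist on a Riemannian manifold, and they give a local existence result for surfaces.
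Lemma~\ref{lem:pert} yields local existence in every dimension, for the Riemannian distance itself.

\begin{theorem}
Let $M$ be a smooth Riemannian manifold, $o\in M$ and $0<\alpha<2$. Then $\rho^\alpha$ is N.D. on some ball centered at $o$.
\end{theorem}

\noindent
{\bf Proof.}
Use normal coordinates at $o$, and let $n=\dim M$.
The function $\rho^2$ is smooth near $(0,0)$ and vanishes to second order on the diagonal.
Hence $\rho(x,y)^2=\langle Q(x,y)(y-x),y-x\rangle$ with $Q$ smooth and $Q(0,0)=I$.
With $z=y-x$ and $\theta=z/|z|$,
$$
\eps^{-\alpha}\rho(\eps x,\eps y)^\alpha-|z|^\alpha=|z|^\alpha\big(\langle Q(\eps x,\eps y)\theta,\theta\rangle^{\alpha/2}-1\big).
$$
After multiplication by $\zeta(x)\zeta(y)$, with $\zeta$ as in \S\ref{subsec:PD}, this satisfies the hypotheses of Lemma~\ref{lem:pert} as $\eps\to0$.
Let $u\in C_c^\infty(\{|x|<2\})$ be real with $\int u=0$. Then
$$
-\iint|x-y|^\alpha u(x)u(y)\,dx\,dy=c\int|\hat u(\xi)|^2|\xi|^{-n-\alpha}d\xi\ge c\|u\|_{(\alpha)}^2.
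$$
Therefore $\iint\rho(\eps x,\eps y)^\alpha u(x)u(y)\,dx\,dy\le0$ for all such $u$, once $\eps$ is small.
By continuity $\rho^\alpha$ is N.D. on $B(o,2\eps)$. \qed

\end{document}
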